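\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dip}{\upsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution on a nonzero background]{Soliton resolution for the two-component Camassa--Holm system on a nonzero background, with or without dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the two-component Camassa--Holm system with nonzero background density or nonzero linear dispersion. This includes the dispersive Camassa--Holm equation. The result covers all data of finite energy and every weak solution that satisfies the local energy inequality, whether it is conservative, dissipative, or in between. As time tends to infinity, the velocity becomes a sum of at most countably many separating solitary waves, up to radiation that tends to zero uniformly. Although dissipation destroys the conservation of the spectrum, we show that it moves each isolated eigenvalue monotonically, and that a localized reflection coefficient is still almost constant along rays.
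\end{abstract}

\maketitle

\section{Introduction}

Solutions of the Camassa--Holm (CH) equation may break in finite time, and afterwards they can be continued in many ways. We determine their behavior for large times, for every continuation that does not create energy, in the regime where solitary waves coexist with dispersive radiation.

Our setting is the two-component Camassa--Holm (2CH) system \cite{OR,CI} on the line,
\begin{equation}\label{sys}
\begin{gathered}
u_t+uu_x+P_x=0,\qquad \rho_t+(u\rho)_x=0,\\
P-P_{xx}=u^2+2\kappa u+\tfrac12u_x^2+\tfrac12(\rho^2-k^2),
\end{gathered}
\end{equation}
with $u\to0$ and $\rho\to k$ at infinity. Throughout, $\kappa$ and $k$ are real constants with
\[
(\kappa,k)\ne(0,0).
\]
For $\rho=k=0$ this is the shallow water equation of Camassa and Holm \cite{CH} with linear dispersion. For $\kappa=0$ it is the system studied by Grasmair, Grunert, and Holden \cite{GGH}, who proved that conservative solutions depend continuously on their data at each fixed time, and that smooth solutions with $k>0$ approximate conservative solutions of the CH equation. At wave breaking, energy concentrates on a null set. It may be retained \cite{BC,HR,GHR4}, removed \cite{BC2,XZ,GHR5}, or partly removed \cite{GHR}. All of these rules respect a local energy inequality, and that is the only property of them that we use.

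The phase speeds of linear waves fill the band
\begin{equation}\label{band}
\Sigma=[\gamma_-,\gamma_+],\qquad \gamma_\pm=\kappa\pm\sqrt{\kappa^2+k^2},
\end{equation}
and for each $c\notin\Sigma$ there is a solitary wave $U_c(x-ct)$. The soliton resolution conjecture predicts that every solution splits into such waves and decaying radiation. For the CH equation with $\kappa>0$ this was proved by Boutet de Monvel, Kostenko, Shepelsky, and Teschl \cite{BKST} for smooth, rapidly decaying data with $u-u_{xx}+\kappa>0$, a condition that excludes wave breaking. Asymptotic stability of smooth solitons and their trains is treated in \cite{CLLW}, and inverse scattering for the 2CH system in \cite{HI}. In the case $\kappa=k=0$, which we do not consider, there is no radiation. There the resolution into peakons was established by Eckhardt and Teschl \cite{ET} for integrable momentum; see also \cite{Eck,CEK,Mol}. These results need decay, a sign condition, or closeness to solitary waves, and all of them concern solutions that conserve energy.

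Our main result, Theorem~\ref{thm:main}, needs none of these assumptions. For every weak solution of finite energy that satisfies the local energy inequality, there are speeds $c_j\notin\Sigma$ and positions $x_j(t)=c_jt+o(t)$, with $|x_i(t)-x_j(t)|\to\infty$ for $i\neq j$, such that
\[
\Big\lVert u(t)-\sum_{|j|\le N(t)}U_{c_j}(\,\cdot-x_j(t))\Big\rVert_{L^\infty}\to0\qquad\text{as }t\to\infty,
\]
where $N(t)\to\infty$. If $k=0$, the convergence also holds in the uniformly local energy norm. We obtain no rate and no asymptotic formula for the radiation.

The main difficulty is that dissipation changes the scattering data in a way that cannot be computed, while for $H^1$ data the usual scattering data are not even available. We therefore classify the local limits of the solution as $t\to\infty$, following the compactness and rigidity scheme of Martel and Merle \cite{MM}.

Section~\ref{sec:2} defines the class of solutions. Section~\ref{sec:3} collects facts about the spectral problem, for which we use the low regularity formulation of Eckhardt and Kostenko \cite{EK,Eck,EK2}. In Section~\ref{sec:4} we show that the Lax pair survives with the dissipation as a source term, and that the eigenvalues outside $\Sigma$ move monotonically towards $\Sigma$. Section~\ref{sec:5} contains the central step, that all limits are reflectionless on $\Sigma$. The statement is modeled on the theorems of Breimesser and Pearson \cite{BP} and Remling \cite{Rem} for spatial translations, but the proof is different. We evaluate a reflection coefficient at distance of order $t^{-1/2}$ from the spectrum and follow it along rays moving with the group velocity. This can be viewed as a nonlinear version of testing by wave packets \cite{IT}. In Section~\ref{sec:6} we prove that a limit with an eigenvalue $c$ can occur only along $x/t\to c$, so that each limit has at most one eigenvalue. In Section~\ref{sec:7} we identify the limits as solitary waves and prove the resolution.

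\section{Admissible solutions in Eulerian coordinates}\label{sec:2}

We begin with the phase space. It differs from the one in \cite{GGH} in that the condition on $\mu$ is an inequality, which makes it closed under weak limits.

\begin{definition}[Eulerian coordinates]
For $E>0$, the set $\D_E$ consists of the triples $X=(u,\rho,\mu)$ with $u\in H^1(\R)$, $\rho=k+\bar\rho$, $\bar\rho\in L^2(\R)$, and $\mu$ a positive Radon measure, such that
\[
\mu\ge(u_x^2+\bar\rho^2)\,dx,\qquad \norm u_{L^2}^2+\mu(\R)\le E.
\]
With $X$ we associate the measures
\[
\nu=\mu+2k\bar\rho\,dx,\qquad \dip=\nu+(k^2-u_x^2)\,dx,\qquad V=(|u|+|u_x|+|\bar\rho|)\,dx+\mu,
\]
and the function $P=\frac12e^{-|\cdot|}*(u^2+2\kappa u+\frac12\nu)$.
\end{definition}

Note that $\dip\ge\rho^2dx\geq0$. We say that $X_n\to X$ \emph{locally} if $u_n\to u$ locally uniformly, $\bar\rho_n\rightharpoonup\bar\rho$ in $L^2$, and $\mu_n\to\mu$ vaguely. This makes $\D_E$ a compact metrizable space. The convergence is called \emph{tight} if the energy measures $u_n^2dx+\mu_n$ are also uniformly tight. In that case $u_n\to u$ uniformly.

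\begin{definition}[Admissible solutions]\label{def:adm}
A family $X(t)\in\D_E$, $t\ge0$, is an admissible solution if $u$ is continuous, $\bar\rho(t)$ is weakly continuous, $\mu(t)$ is vaguely right-continuous, and
\begin{subequations}
\begin{gather}
u_t+uu_x+P_x=0,\qquad \rho_t+(u\rho)_x=0,\label{weak}\\
(u^2+\mu)_t+(u\mu+2Pu-2\kappa u^2)_x=-D\label{energy}
\end{gather}
\end{subequations}
in the sense of distributions on $(0,\infty)\times\R$, for some measure $D\ge0$. It is conservative if $D=0$. A \emph{profile} along $(t_n,x_n)$, where $t_n\to\infty$, is a local limit of the translates $X(t_n,\cdot+x_n)$.
\end{definition}

\begin{remark}
In the Lagrangian constructions \cite{HR,GHR4,GHR5,GHR}, the measure $\mu$ is the push-forward of a density $h$ under the characteristics. This density satisfies $h_t=2(U^2+2\kappa U-P)U_\xi$, where $U$ is the Lagrangian velocity, except for downward jumps at wave breaking. Pushing forward gives \eqref{energy}, with $D$ recording the jumps. Thus the conservative, dissipative, and $\alpha$-dissipative solutions are admissible.
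\end{remark}

The letters $C$ and $a$ denote large and small positive constants. They may depend on $\kappa$, $k$, $E$, and the spectral intervals or compact sets under discussion. We fix an even mollifier $\phi\geq0$ supported in $(-1,1)$ and put $\phi_R=R^{-1}\phi(\cdot/R)$.

The functions $u$, $P$, and $P_x$ are bounded in $L^2\cap L^\infty$. Hence $u$ is Lipschitz in time with values in $L^2$, and the flux in \eqref{energy} has total variation at most $C$ at each time. Testing \eqref{energy} with cutoff functions gives
\begin{equation}\label{tail}
D((0,\infty)\times\R)\le E,\qquad
\int_{|x|\ge2R}(u^2dx+d\mu)(t)\le\int_{|x|\ge R}(u^2dx+d\mu)(0)+\frac{Ct}R.
\end{equation}
Subtracting the equation for $u^2$ from \eqref{energy} and adding $2k$ times the equation for $\rho$, we obtain
\begin{equation}\label{nu}
\nu_t+(u\nu)_x=2(u^2+2\kappa u-P-k^2)u_x-D.
\end{equation}

Finally, let
\[
\Delta(c)=c^2-2\kappa c-k^2=(c-\gamma_-)(c-\gamma_+).
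\]
For $c\notin\Sigma$, let $\gamma(c)$ be the nearer endpoint of $\Sigma$. The \emph{solitary wave} $U_c$ is the even continuous function with $U_c(0)=c-\gamma(c)$ which is strictly monotone on $(0,\infty)$, tends to zero at infinity, and satisfies
\begin{equation}\label{soliton}
(c-U_c)^2(U_c')^2=U_c^2\,\Delta(c-U_c).
\end{equation}
It exists and is unique by separation of variables. It is smooth unless $\gamma(c)=0$, which requires $k=0$ and gives a cuspon; see \cite{CI,Len}. As $c$ approaches $\Sigma$, both $\norm{U_c}_{L^\infty}$ and $\norm{U_c'}_{L^2}$ tend to zero, the latter because $\int (U_c')^2dx=2\int|U_c'|\,|dU_c|$.

\section{The spectral problem}\label{sec:3}

In this section $X\in\D_E$ is fixed. The spectral parameter $z$ ranges over a compact subset of $\mathbb C\setminus\{0\}$, and we always write
\[
\zeta=\frac1{2z},\qquad \alpha_0=\tfrac14-\kappa z-k^2z^2=z^2\Delta(\zeta),\qquad \alpha=(\alpha_0-zu)\,dx-z^2\nu.
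\]

Let $H=H^1(\R)$ with $\langle f,\psi\rangle_H=\int(f'\psi'+\frac14f\psi)\,dx$. The function $K_x=e^{-|\cdot-x|/2}$ has norm one and satisfies $\langle K_x,\psi\rangle_H=\psi(x)$. Put $\omega(\psi)=\int((u+\kappa)\psi+u_x\psi')\,dx$ and define the bilinear form
\[
Q_z(f,\psi)=\langle f,\psi\rangle_H-z\,\omega(f\psi)-z^2\int f\psi\,d\dip.
\]
On $H\oplus L^2(\dip)$, let $T$ be the self-adjoint operator with quadratic form $\frac12\omega(f^2)+\int fw\,d\dip$ at $(f,w)$. Then $\norm T\le C$, and we call the spectrum of $T$ the spectrum of $X$. The quadratic form of $I-2zT$ is $Q_z(f,f)+\int(w-zf)^2d\dip$, so that
\begin{equation}\label{schur}
(I-2zT)(f,w)=(f_0,0)\iff w=zf\ \text{ and }\ Q_z(f,\cdot)=\langle f_0,\cdot\rangle_H.
\end{equation}

For real $\zeta\notin\Sigma$ we have $\alpha_0>0$, and $Q_z$ is a compact perturbation of the coercive form $\int(f'\psi'+\alpha_0f\psi)\,dx$. Estimating the perturbation gives
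\begin{equation}\label{coer}
\norm f_H^2\le C\big(|Q_z(f,f)|+\norm f_{L^\infty}\norm f_H\big).
\end{equation}
It follows that the spectrum outside $\Sigma$ is discrete, and that the negative index of $Q_z$ is the number of eigenvalues beyond $\zeta$. An eigenvector with eigenvalue $\zeta$ has the form $(f,zf)$. We call $f$ an eigenfunction, and say that it is normalized if $(f,zf)$ has norm one.

With $g=f'-zu_xf$, the equation $Q_z(f,\cdot)=0$ is locally equivalent to
\begin{equation}\label{ode}
Y'=AY,\qquad Y=\begin{pmatrix}f\\g\end{pmatrix},\qquad A=\begin{pmatrix}zu_x&1\\ \alpha&-zu_x\end{pmatrix}.
\end{equation}
We take $g$ right-continuous. The Wronskian $Y_1\wedge Y_2=f_1g_2-g_1f_2$ of two solutions is constant.

\begin{lemma}\label{lem:ode}
\textup{(i)} Every solution of \eqref{ode} satisfies
\[
|Y(x)|\le e^{C(1+|x-y|)}|Y(y)|,\qquad |Y(x)|\le C\sup_{0\le s\le1}|f(x\pm s)|.
\]
\textup{(ii)} Let $X_n\to X$ locally and $z_n\to z$. Solutions $Y_n$ with $Y_n(0)$ bounded have a subsequence that converges almost everywhere to a solution $Y$ for $X$, with $f_n\to f$ locally uniformly. Every solution for $X$ arises in this way.
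\end{lemma}

\begin{proof}
The variables $p=e^{-zu}f$ and $q=e^{zu}g$ satisfy $p'=e^{-2zu}q$ and $q'=e^{2zu}p\,\alpha$. The first bound in (i) follows from Gronwall's inequality on unit intervals. In (ii), the $p_n$ are locally equi-Lipschitz and the $q_n$ are locally bounded in $BV$. We can therefore extract limits and pass to the limit in these two equations. Two solutions with Wronskian one have limits with Wronskian one, so every solution is obtained. If the second bound in (i) failed, (ii) would produce a nontrivial solution with $f=0$ on an interval, and hence $g=0$ there. This contradicts the first bound.
\end{proof}

In particular, $Y$ vanishes at $\pm\infty$ if $f$ is in $H^1$ near $\pm\infty$. By constancy of the Wronskian, nonzero eigenvalues are simple. We list the eigenvalues outside $\Sigma$ as
\[
c_1(X)>c_2(X)>\dots>\gamma_+,\qquad c_{-1}(X)<c_{-2}(X)<\dots<\gamma_-,
\]
and continue a finite list with the value $\gamma_+$ or $\gamma_-$, respectively.

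Let $\sigma_x$ be the spectral measure of $T$ for the unit vector $(K_x,0)$. Thus $\sigma_x(\{c\})=f(x)^2$ for a normalized eigenfunction $f$ with eigenvalue $c$. For $\zeta$ outside the spectrum, the Green function is defined by $Q_z(G_z(x,\cdot),\psi)=\psi(x)$ for all $\psi\in H$. By \eqref{schur},
\begin{equation}\label{green}
G_z(x,x)=-\zeta S_x(\zeta),\qquad S_x(\zeta)=\int\frac{d\sigma_x(c)}{c-\zeta}.
\end{equation}

\begin{lemma}\label{lem:spec}
\textup{(i)} If $X_n\to X$ locally, then the measures $\sigma_x$ converge weakly for each $x$.

\textup{(ii)} If $X_n\to X$ tightly, then $c_j(X_n)\to c_j(X)$ for each $j$.

\textup{(iii)} Suppose that a circle $|\zeta-c|=\eta$, which does not meet or enclose $\Sigma$, has distance at least $\eta/2$ from the spectrum. Then the normalized eigenfunctions $f_j$ with eigenvalues inside it satisfy
\[
\Big|\sum_jf_j(x)f_j(y)\Big|\le Ce^{-a|x-y|},
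\]
with constants independent of $X\in\D_E$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{gauge}
Q_z(e^{zu}p,e^{zu}\psi)=\int e^{2zu}p'\psi'\,dx+\int e^{2zu}p\psi\,d\alpha.
\end{equation}

(i) For nonreal $z$, the functions $e^{-zu_n}G_z^{X_n}(x,\cdot)$ are bounded in $H$. We may pass to the limit in \eqref{gauge} for $\psi\in C_c^\infty$, so each weak limit equals $e^{-zu}G_z^X(x,\cdot)$. Hence the Stieltjes transforms \eqref{green} converge.

(ii) The forms \eqref{gauge} converge in norm, by tightness and the local compactness of the embedding of $H$ into the continuous functions. Thus their negative indices converge whenever $\zeta\notin\Sigma$ is real and not an eigenvalue of $X$.

(iii) This is the argument of Combes and Thomas \cite{CT}. On the circle, $Q_z\colon H\to H^*$ has an inverse of norm at most $C$. If $\chi$ is bounded and $|\chi'|\le a$, then
\[
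Q_z(e^{-\chi}f,e^{\chi}\psi)-Q_z(f,\psi)=\int(\chi'f'\psi-\chi'f\psi'-\chi'^2f\psi)\,dx,
\]
which is a form of norm $O(a)$. For small $a$ we get $\norm{e^\chi G_z(x,\cdot)}_H\le Ce^{\chi(x)}$. The choice $\chi=a\min(|\cdot-x|,|y-x|)$ yields $|G_z(x,y)|\le Ce^{-a|x-y|}$. The sum in question equals $\frac1{2\pi i}\oint G_z(x,y)\,d\zeta/\zeta$.
\end{proof}

For $\im z>0$, let $Y_\pm$ be the Weyl solutions, whose first components $f_\pm$ are in $H^1$ near $\pm\infty$. They are obtained by extending $G_z(x_0,\cdot)$ from either side of $x_0$. We set
\[
W=Y_+\wedge Y_-,\qquad M_\pm=\pm\frac{g_\pm}{zf_\pm},\qquad L(Y)=\im\big(g\,\overline{zf}\big).
\]
From \eqref{ode} one computes $L(Y)'=-\im z\,\big(|f'|^2+\frac14|f|^2+|zf|^2\dip\big)$. Hence $L_\pm:=\pm L(Y_\pm)$ is positive, $L_+$ decreases, $L_-$ increases, and $M_\pm$ are Herglotz functions of $z$. Lemma~\ref{lem:ode} gives
\begin{equation}\label{lagr}
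L_\pm(x)\ge a\im z\,\Big(|Y_\pm(x)|^2+\int_0^\infty|Y_\pm(x\pm s)|^2ds\Big).
\end{equation}
Moreover,
\begin{equation}\label{GM}
G_z(x,x)=\frac{f_+f_-}W,\qquad S_x(\zeta)=\frac2{M_++M_-}.
\end{equation}

\section{Dissipation moves the eigenvalues towards the band}\label{sec:4}

From now on $X(t)$ is an admissible solution. We first derive its Lax pair, in a form that allows us to compute with smooth functions. Put
\[
A_0=\begin{pmatrix}0&1\\\alpha_0&0\end{pmatrix},\qquad N=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad \beta=\tfrac12u+z(P-u^2-2\kappa u),
\]
and
\[
B_0=-\zeta A_0+\beta N,\qquad B=B_0-uA.
\]

Let a superscript $m$ denote mollification with $\phi_{1/m}$ in $x$, followed by a smooth average over the times in $(t,t+\delta_m)$, where $0<\delta_m\le1/m$. By Jensen's inequality $X^m(t)\in\D_E$. Since $A$ is affine in $X$, the matrix $A^m$ is the one that belongs to $X^m$. Right-continuity and \eqref{tail} show that $X^m(t)\to X(t)$ tightly for every $t$. Let $V^m$ denote the mollification of $V+|P|\,dx$. Then
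\begin{equation}\label{size}
|A^m-A_0|+|B^m+\zeta A_0|\le CV^m,\qquad \norm{V^m(t)}_{L^1+L^2}\le C.
\end{equation}

\begin{lemma}\label{lem:lax}
The $\delta_m$ can be chosen so that
\begin{equation}\label{lax}
A^m_t-B^m_x+[A^m,B^m]=F^m:=z^2D^mN+R^m,\qquad |R^m|\le Cr^m,
\end{equation}
where $r^m$ is independent of $z$ and tends to zero in $L^1((0,t)\times\R)$ for every $t$.
\end{lemma}

\begin{proof} There are three steps.

{\bf Step 1. The weak zero curvature equation.} We have
\[
A_t-B_x+[A,B_0]=z^2DN.
\]
Indeed, the diagonal entries on the left are $\pm z(u_t+uu_x+P_x)_x$ by the equation for $P$, and the upper right entry is zero. The lower left entry equals
\[
-z(u_t+uu_x+P_x)-z^2\big(\nu_t+(u\nu)_x-2(u^2+2\kappa u-P-k^2)u_x\big),
\]
which is $z^2D$ by \eqref{nu}. Thus \eqref{lax} holds with $R^m=[A^m,B^m]-[A,B_0]^m$.

{\bf Step 2. Mollification in space.} We use a commutator estimate in the spirit of \cite{DL}. Let $\langle\cdot\rangle$ denote convolution with $\phi_\theta$, $\theta=1/m$, and let $S=\operatorname{diag}(1,-1)$. Then
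\[
[\langle A\rangle,\langle B\rangle]-\langle[A,B_0]\rangle=z\big(\langle u_x\rangle\langle\beta\rangle-\langle u_x\beta\rangle\big)[S,N]-[\langle A\rangle,\langle uA\rangle].
\]
The first term tends to zero in $L^1(\R)$ because $u_x,\beta\in L^2$. By antisymmetry, the last commutator equals
\[
\frac12\iint\phi_\theta(x-y)\phi_\theta(x-y')\,(u(y')-u(y))\,[A(dy),A(dy')].
\]
The measure $\nu$ enters $A$ only as a multiple of $N$, so no product of two such measures occurs. If $w$ and $\tilde V$ are the averages of $|u_x|$ and $V$ over $[x-\theta,x+\theta]$, the integral is therefore bounded by $C\theta w(1+w)\tilde V$. Now $V$ is the sum of $\mu$ and an $L^2$ function, and $\theta w^2\le\int_{x-\theta}^{x+\theta}u_x^2$. Hence the $L^1$ norm is at most
\[
C\Big(\sqrt\theta+\sup_x\int_{x-\theta}^{x+\theta}u_x^2\,dy\Big).
\]
For each $t$ both terms thus tend to zero in $L^1(\R)$, and they stay bounded. Dominated convergence gives convergence in $L^1((0,t)\times\R)$.

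{\bf Step 3. Mollification in time.} The remainder $R^m$ differs from the time average of the expression in Step 2 by $[A^m,B^m]$ minus the time average of $[\langle A\rangle,\langle B\rangle]$. In this difference we may replace $A$ and $B$ by $A-A_0$ and $B+\zeta A_0$. For fixed $m$, the spatial mollifications of these belong to $L^\infty_tL^2_x$. So the difference tends to zero in $L^1((0,m)\times\R)$ as $\delta_m\to0$.

Finally, $R^m$ is a Laurent polynomial in $z$ of fixed degree, and convergence at finitely many $z$ implies convergence of its coefficients. We let $r^m$ be the sum of their norms.
\end{proof}

With $e^m=D^m+r^m$ we have, for $s<t$,
\begin{equation}\label{err}
|F^m|\le Ce^m,\qquad \limsup_{m\to\infty}\int_s^t\!\!\int e^m\,dx\,dt'\le D((s,\infty)\times\R).
\end{equation}
If $Y(t,x)$ is smooth and $Y_x=A^mY$, then \eqref{lax} shows that
\begin{equation}\label{Z}
Z=Y_t-B^mY\quad\text{satisfies}\quad Z_x=A^mZ+F^mY.
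\end{equation}

\begin{theorem}\label{thm:mono}
The function $c_j(X(t))$ is nonincreasing for $j>0$ and nondecreasing for $j<0$. It is constant if the solution is conservative.
\end{theorem}

\begin{proof}
Let $j>0$, the other case being analogous, and fix $\gamma>\gamma_+$. The function $c(t)=c_j(X^m(t))$ is continuous by Lemma~\ref{lem:spec}, and $Q_z$ depends smoothly on $t$ for $X^m$. Suppose that $c(t)>\gamma$, and let $z=1/(2c)$ and $f$ be the normalized eigenfunction. Since $Q_z(f,f)=0$,
\[
z\,(\partial_zQ_z)(f,f)=-\norm f_H^2-z^2\int f^2d\dip=-1.
\]
As the eigenvalue is simple and $Q_z$ is Fredholm, the implicit function theorem shows that $z$ and $f$ are locally smooth in $t$. Differentiating $Q_z(f,f)=0$ gives
\[
\frac{\dot z}z=(\partial_tQ_z)(f,f)=-\int\big(zu^m_tf^2+2zu^m_{xt}fg+z^2\nu^m_tf^2\big)dx=\int Y\wedge A^m_tY\,dx.
\]
Insert \eqref{lax}. The term $Y\wedge(B^m_x-[A^m,B^m])Y=(Y\wedge B^mY)_x$ integrates to zero, and therefore
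\[
-\frac{\dot c}c=\frac{\dot z}z=z^2\int f^2D^m\,dx+\int Y\wedge R^mY\,dx.
\]
Here $|Y|\le C$ by Lemma~\ref{lem:ode}, so $\dot c\le C\norm{r^m(t)}_{L^1}$. For $s<t$ we conclude that
\[
\max(c(t),\gamma)\le\max(c(s),\gamma)+C\int_s^t\norm{r^m}_{L^1}dt'.
\]
Let $m\to\infty$, using Lemma~\ref{lem:spec}(ii), and then $\gamma\to\gamma_+$. If $D=0$, the estimate also holds with $s$ and $t$ interchanged on the two sides.
\end{proof}

\section{Profiles are reflectionless}\label{sec:5}

We call $X\in\D_E$ \emph{reflectionless} if, for every $x$, the boundary values of $\arg S_x$ from the upper half-plane equal $\pi/2$ almost everywhere on $\Sigma$. The goal of this section is to show that every profile has this property.

Let $I\subset\R\setminus\{0\}$ be a compact interval on which $\zeta$ lies in the interior of $\Sigma$. Near $I$, define the analytic function $\xi(z)$ by $\xi^2=-\alpha_0$ and $\xi/z>0$ on $I$. Then $\xi'=(2k^2z+\kappa)/(2\xi)$ is positive on $I$. The group velocity is
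\[
v=\frac{(\zeta\xi)'}{\xi'}.
\]
It is not constant on any interval. Otherwise $\xi(\zeta-v)$ would be constant, and hence zero, since $\xi$ vanishes at an edge of the band. As $v$ is analytic, it suffices to consider intervals $I$ on which $v'\ne0$, and we assume this.

Let $X$ be smooth, and let $z=\lambda+i\eps$ with $\lambda\in I$ and $0<\eps\le\eps_0$, where $\eps_0$ is small. In the variable $\hat Y=(f,g/\xi)$, the matrix $A_0$ becomes $\xi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, whose eigenvectors are $(1,\pm i)$ with eigenvalues $\pm i\xi$. The form $\hat L(Y)=\im(\bar fg/\xi)$ satisfies
\begin{equation}\label{Lhat}
\hat L(Y)=\frac{\lambda}{\xi(\lambda)|z|^2}\,L(Y)+O(\eps|Y|^2),\qquad\text{so}\qquad|\hat L(Y_\pm)|\le CL_\pm
\end{equation}
by \eqref{lagr}. With $n_\pm=zM_\pm/\xi$, we define the localized reflection coefficient
\begin{equation}\label{b}
b=\frac{n_++\overline{n_-}}{n_++n_-},\qquad\text{for which}\qquad 1-|b|^2=-\frac{4\hat L(Y_+)\hat L(Y_-)}{|\hat Y_+\wedge\hat Y_-|^2}.
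\end{equation}
Its variation will be controlled by
\[
h=\im\frac{M_+M_--1}{M_++M_-}=\frac{(1+|M_+|^2)\im M_-+(1+|M_-|^2)\im M_+}{|M_++M_-|^2}.
\]
This is a positive harmonic function of $z$ in the upper half-plane, and
\begin{equation}\label{h}
ah\le\frac{|Y_+|^2L_-+|Y_-|^2L_+}{|W|^2}\le Ch.
\end{equation}
We also need the truncated maximal function
\[
V^*(x)=\min\Big(1,\ \sup_{\ell\ge1}\frac1\ell\int_{x-\ell}^{x+\ell}V\,dy\Big).
\]
The $L^2$ and weak $L^1$ maximal inequalities give $\norm{V^*}_{L^2}\le C$.

\begin{lemma}\label{lem:local}
\textup{(i)} For every interval $J\subset I$,
\[
\int_Jh(x,\lambda+i\eps)\,d\lambda\le C\big(|J|+\eps+V^*(x)\big).
\]
\textup{(ii)} We have $|b|\le C$ and, for every $K\ge1$,
\[
|b(x,\lambda+i\eps)|\le Ce^{-aK}+Ce^{CK}\int_{|y-x|\le K/\eps}V\,dy.
\]
\end{lemma}

\begin{proof}
(i) Let $\eta=|J|+2\eps+V^*(x)$ and $\lambda_0\in J$. The Poisson formula in the half-plane $\im z>\eps$ bounds the integral by $C\eta\,h(x,\lambda_0+i\eta)$. It remains to show that $h\le C$ at $z=\lambda_0+i\eta$. Since $4\im M_+\im M_-\le|M_++M_-|^2$, this follows once we know that
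\[
L_\pm(x)\ge a|Y_\pm(x)|^2.
\]
If $\eta\ge\eps_0$, this is contained in \eqref{lagr}. If $\eta<\eps_0$, then $\int_{|y-x|\le1/\eta}V\le1$ and $|\im\xi|\le C\eta$. Gronwall's inequality for $\hat Y$ gives $|Y(y)|\ge a|Y(x)|$ for $|y-x|\le1/\eta$, and we use the integral in \eqref{lagr}.

(ii) By \eqref{Lhat}, $|\im n_-|\le C\im M_-\le C|n_++n_-|$, which proves $|b|\le C$. For the second bound we may assume that the integral, call it $\theta$, is at most one. Put $\ell=K/\eps$ and write
\[
\hat Y_+(x+\ell)=s_1(1,i)+s_2(1,-i).
\]
Then $|s_1|^2-|s_2|^2=\hat L(Y_+)\ge-C\eps|Y_+|^2$, so $|s_2|\le2|s_1|$. The propagator from $x+\ell$ to $x$ differs from that of $A_0$ by $O(e^{CK}\theta)$, and $\im\xi\ge a\eps$. Hence $\hat Y_+(x)$ is a multiple of $(1,i)+O(e^{-aK}+e^{CK}\theta)$. If this error is small, then $n_+$ equals $i$ up to an error of the same size. The same holds for $n_-$, and the bound follows. If the error is not small, we use $|b|\le C$.
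\end{proof}

\begin{theorem}\label{thm:refl}
Every profile of an admissible solution is reflectionless.
\end{theorem}

\begin{proof}
Consider a profile along $(t_n,x_n)$. By translation it suffices to treat $x=0$. We work with the smooth states $X^m(t)$ and divide the proof into four steps.

{\bf Step 1. A transport inequality for $|b|^2$.} We claim that, at $z=\lambda+i\eps$,
\begin{align}
\big|\partial_x|b|^2\big|&\le C\eps(1+V^m)h,\label{bx}\\
\big|(\partial_t+v(\lambda)\partial_x)|b|^2\big|&\le C\eps(\eps+V^m)h+C\int e^m(t,y)h(t,y)\,dy.\label{bt}
\end{align}
The function $G_z(x_0,\cdot)\in H$ depends smoothly on $t$. We may therefore choose $Y_\pm$ smooth in $(t,x)$, with $\partial_tY_\pm$ square integrable near $\pm\infty$. Let $Z_\pm$ be as in \eqref{Z}. Then
\[
(\partial_t+v\partial_x)Y_\pm=(B^m+vA^m)Y_\pm+Z_\pm,
\]
and we estimate the effect of the two terms on the second formula in \eqref{b}.

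A variation $\delta\hat Y_\pm=\Gamma\hat Y_\pm$ with a traceless matrix $\Gamma$ leaves the Wronskian unchanged. Since $2i\hat L=\overline{\hat Y}\wedge\hat Y$, it changes $2i\hat L$ by $\overline{\hat Y}\wedge(\Gamma-\bar\Gamma)\hat Y$. By \eqref{Lhat} and \eqref{h}, it changes $|b|^2$ by at most $C|\im\Gamma|\,h$, where $\im\Gamma$ is taken entrywise.

In the variable $\hat Y$, the matrix $B^m+vA^m$ equals $(v(\lambda)-\zeta)\xi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ plus a finite sum of further terms. Each of these is a real function bounded by $CV^m$, times a matrix that is analytic in $z$ and real on $I$. Their imaginary parts are $O(\eps V^m)$. The definition of $v$ gives $\im((v(\lambda)-\zeta)\xi)=O(\eps^2)$. This accounts for the first term in \eqref{bt}. The same argument applied to $A^m$ proves \eqref{bx}.

Next, \eqref{Z} gives $(Y_+\wedge Z_+)_x=Y_+\wedge F^mY_+$. Writing $Z_+=s_1Y_++s_2Y_-$, we obtain
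\[
|s_2W|=|Y_+\wedge Z_+|\le C\int_x^\infty e^m|Y_+|^2\,dy.
\]
The term $s_1Y_+$ does not affect $|b|^2$. The term $s_2Y_-$ leaves $W$ unchanged and changes $\hat L(Y_+)$ by at most $C|s_2||b||W|$. Its effect on $|b|^2$ is therefore at most
\[
\frac{CL_-(x)}{|W|^2}\int_x^\infty e^m|Y_+|^2\,dy\le C\int_x^\infty e^m\,\frac{L_-|Y_+|^2}{|W|^2}\,dy\le C\int e^mh\,dy,
\]
because $L_-$ is increasing. The term $Z_-$ is treated symmetrically, and \eqref{bt} follows.

{\bf Step 2. Integration along rays.} Fix $t_0\geq0$ and $s\in(0,1)$. For large $n$ put
\[
\tau=t_n-t_0,\qquad w=\sqrt\tau,\qquad \eps=s/\sqrt\tau.
\]
For $t_0\le t\le t_n$ and $r=t_n-t$, define
\[
\Phi(t)=\int_I\int\phi_w\big(x-x_n+v(\lambda)r\big)\,|b(t,x,\lambda+i\eps)|^2\,dx\,d\lambda.
\]
The derivative $\Phi'$ is the same integral with $|b|^2$ replaced by $(\partial_t+v\partial_x)|b|^2$.

The weight vanishes unless $|x-x_n|\le C(r+w)$. Since $v'\ne0$, for fixed $x$ it is supported in a $\lambda$-interval of length at most $Cw/(r+w)$. Also, $\eps\le2w/(r+w)$. Hence \eqref{bt} and Lemma~\ref{lem:local}(i) give
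\begin{align*}
|\Phi'(t)|&\le\frac{C\eps}w\int_{|x-x_n|\le C(r+w)}(\eps+V^m)\Big(\frac w{r+w}+V^*\Big)dx+C\norm{e^m(t)}_{L^1}\\
&\le\frac{C\eps}w\Big(1+\frac w{\sqrt{r+w}}\Big)+C\norm{e^m(t)}_{L^1}.
\end{align*}
In the second line we used \eqref{size}, the bounds $V^*\le1$ and $\norm{V^*}_{L^2}\le C$, and $\eps\sqrt{r+w}\le 2$. The integral of the first term over $0\le r\le\tau$ is at most $C\eps\tau/w=Cs$.

At the final time, \eqref{bx} and Lemma~\ref{lem:local}(i) with $J=I$ show that replacing $x$ by $x_n$ in $|b|^2$ changes $\Phi(t_n)$ by at most $C\eps\int_{|x-x_n|\le w}(1+V^m)\,dx\le Cs$. Altogether,
\begin{equation}\label{key}
\int_I|b(t_n,x_n,\lambda+i\eps)|^2d\lambda\le\Phi(t_0)+Cs+C\int_{t_0}^{t_n}\norm{e^m}_{L^1}dt.
\end{equation}

{\bf Step 3. The initial term tends to zero.} Let $V$ belong to $X^m(t_0)$. By \eqref{tail} and the Cauchy--Schwarz inequality, its integral over any interval of length $O(\tau)$ is $o(\sqrt\tau)$, uniformly in $m$ and in the position of the interval. Fix $K\geq1$, and let $\theta(\lambda)$ be the integral of $V$ over $|y-x_n+v(\lambda)\tau|\le w+K/\eps$. Fubini's theorem gives
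\[
\int_I\theta(\lambda)\,d\lambda\le C\,\frac{w+K/\eps}{\tau}\,o(\sqrt\tau)\to0\qquad\text{as }n\to\infty.
\]
By Lemma~\ref{lem:local}(ii), $\Phi(t_0)\le Ce^{-aK}+o(1)$. As $K$ is arbitrary, $\Phi(t_0)\to0$ uniformly in $m$.

{\bf Step 4. Passage to the limit.} Choose $m=m(n)$ so large that $X^m(t_n,\cdot+x_n)$ converges to the given profile, and that the last integral in \eqref{key} is at most $D((t_0,\infty)\times\R)+1/n$. This is possible by \eqref{err}. Let
\[
\vartheta_n(z)=\arg(M_++M_-)(t_n,x_n,z+i\eps)\in(0,\pi).
\]
By \eqref{GM} and Lemma~\ref{lem:spec}(i), these bounded harmonic functions converge locally uniformly in the upper half-plane to the corresponding function $\vartheta$ of the profile. Their boundary values therefore converge weak-$*$ in $L^\infty(\R)$.

From \eqref{b} we see that $|b|\ge|\cos\arg(n_++n_-)|$, and $\arg(z/\xi)=O(\eps)$. Thus $|\vartheta_n-\pi/2|\le C(|b|+\eps)$ on $I$. By \eqref{key} and lower semicontinuity,
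\[
\int_I|\vartheta(\lambda)-\pi/2|^2d\lambda\le Cs+CD((t_0,\infty)\times\R).
\]
Let $s\to0$ and $t_0\to\infty$. Since $D$ is finite, $\vartheta=\pi/2$ almost everywhere on $I$. In view of \eqref{GM}, this proves the theorem.
\end{proof}

\section{Profiles have at most one eigenvalue outside the band}\label{sec:6}

We now locate the eigenfunctions. By Theorem~\ref{thm:mono}, the limits
\begin{equation}\label{limits}
c_j=\lim_{t\to\infty}c_j(X(t))
\end{equation}
exist. The convergence is uniform in $j$, because the distance from $c_j(X(t))$ to $\Sigma$ is at most its value at $t=0$, which tends to zero as $|j|\to\infty$. Hence the set $\mathcal S$ of limits outside $\Sigma$ can accumulate only at $\gamma_\pm$, and $J_c=\{j\mid c_j=c\}$ is finite for each $c\in\mathcal S$. By Lemma~\ref{lem:spec}(i), all eigenvalues of a profile outside $\Sigma$ belong to $\mathcal S$.

Fix $c\in\mathcal S$, and let $2\eta$ be the distance from $c$ to the rest of $\mathcal S\cup\Sigma$. With the normalized eigenfunctions $f_j(t,\cdot)$ of $X(t)$, put
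\[
\Pi_t(x,y)=\sum_{j\in J_c}f_j(t,x)f_j(t,y).
\]
Lemma~\ref{lem:spec}(iii) applies to every profile, and to $X(t)$ for large $t$. Thus, for large $t$,
\begin{equation}\label{Pi}
|\Pi_t(x,y)|\le Ce^{-a|x-y|}.
\end{equation}
For a profile along $(t_n,x_n)$, Lemma~\ref{lem:spec}(i) gives
\begin{equation}\label{Piconv}
\Pi_{t_n}(x_n+x,x_n+x)\to f(x)^2.
\end{equation}
Here $f$ is the normalized eigenfunction of the profile for $c$, or zero if $c$ is not an eigenvalue.

By \eqref{coer} there is $\delta>0$ such that $\max f^2\ge2\delta$ for every such eigenfunction. If $f(y)^2\ge\delta$, then Lemmas~\ref{lem:ode} and~\ref{lem:spec}(iii) show that
\[
-C(1+|x-y|)\le\log|Y(x)|\le C-a|x-y|.
\]
For $\Lambda_RY=\phi_R*\log|Y|$ and $R\ge1$, this implies
\begin{equation}\label{peak}
\Lambda_RY(y)-\Lambda_RY(x)\ge a|x-y|-CR.
\end{equation}

\begin{theorem}\label{thm:speed}
If a profile along $(t_n,x_n)$ has an eigenvalue $c\notin\Sigma$, then $x_n/t_n\to c$. In particular, a profile has at most one eigenvalue outside $\Sigma$.
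\end{theorem}

\begin{proof}
Let $z=1/(2c)$. We call $(t,x)$ a \emph{center} if $\Pi_t(x,x)>\delta$.

{\bf Step 1. Transport of $\log|Y|$.} Let $\tau\ge1$, and let $X^+$ and $X^-$ be profiles along $(t_n,x_n)$ and $(t_n-\tau,x_n-c\tau)$. We claim that for every nontrivial solution $Y^+$ of \eqref{ode} for $X^+$ there is a nontrivial solution $Y^-$ for $X^-$ with
\begin{equation}\label{osc}
\osc_\R\big(\Lambda_RY^+-\Lambda_RY^-\big)\le C\tau R^{-1/2}\qquad\text{for all }R\ge1.
\end{equation}
Choose $m=m(n)$ so that $X^m$ has the same two limits and $\int_{t_n-\tau}^{t_n}\norm{e^m}_{L^1}dt\to0$. Move the point $(t_n,x_n)$ to the origin. By Lemma~\ref{lem:ode}, along a subsequence there are solutions $Y_n(0,\cdot)$ for $X^m$ that converge to $Y^+$. Extend them by solving $Y_t=B^mY$ on the line $x=0$, and then $Y_x=A^mY$ at each time.

The function $Z$ in \eqref{Z} vanishes at $x=0$. Duhamel's formula and Lemma~\ref{lem:ode}(i) give $|Z|\le e^{C(1+|x|)}\norm{e^m(t)}_{L^1}|Y_n|$. Since $\zeta=c$, it follows from \eqref{size} that
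\[
\big|(\partial_t+c\,\partial_x)\log|Y_n|\big|\le CV^m+e^{C(1+|x|)}\norm{e^m(t)}_{L^1}.
\]
Integrate against $\phi_R(x-y-ct)$ over $-\tau\le t\le0$. For fixed $y$ and $R$ we obtain
\[
\big|\Lambda_RY_n(0,y)-\Lambda_RY_n(-\tau,y-c\tau)\big|\le C\tau R^{-1/2}+o(1).
\]
Normalize $Y_n(-\tau,\cdot-c\tau)$ to have length one at the origin. This changes $\Lambda_R$ only by an additive constant. A subsequence converges to a nontrivial solution $Y^-$, and \eqref{osc} follows.

{\bf Step 2. Every late center has a predecessor.} We claim that there is $C_0$ with the following property. For each $\tau\ge1$ there is $t_*\geq\tau$ such that, for every center $(t,x)$ with $t\ge t_*$, there is a center $(t-\tau,x')$ with
\[
|x-x'-c\tau|\le C_0\tau^{2/3}.
\]
Suppose that this fails for a sequence of centers $(t_n,x_n)$ with $t_n\to\infty$, and pass to profiles $X^\pm$ as in Step 1. By \eqref{Piconv}, $X^+$ has a normalized eigenfunction with $f^+(0)^2\ge\delta$. Let $Y^-$ be the solution given by Step 1. By \eqref{osc} with $R=1$ and Lemma~\ref{lem:ode}(i), it decays exponentially, so its first component is an eigenfunction of $X^-$. Normalize it, and choose $y$ with $f^-(y)^2\ge2\delta$.

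Apply \eqref{peak} to $Y^+$, which is peaked at $0$, and to $Y^-$, which is peaked at $y$. Adding the two inequalities and using \eqref{osc}, we get
\[
2a|y|-CR\le C\tau R^{-1/2}.
\]
The choice $R=\tau^{2/3}$ gives $|y|\le C_0\tau^{2/3}$, where $C_0$ is independent of $\tau$ and of the sequence. By \eqref{Piconv}, $(t_n-\tau,x_n-c\tau+y)$ is a center for large $n$, which is a contradiction.

{\bf Step 3. Iteration.} The centers with $t\le t_*$ form a bounded set. Indeed, if $t_n\le t_*$ and $|x_n|\to\infty$, then $X(t_n,\cdot+x_n)\to(0,k,0)$ by \eqref{tail}. This state has no spectrum outside $\Sigma$, so $\Pi_{t_n}(x_n,x_n)\to0$ by Lemma~\ref{lem:spec}(i).

Iterating Step 2, we find that every center satisfies $|x-ct|\le C_0\tau^{-1/3}t+C_\tau$. As $\tau$ is arbitrary, $x/t\to c$ along centers with $t\to\infty$. If a profile along $(t_n,x_n)$ has the eigenvalue $c$, then \eqref{Piconv} provides a fixed $y$ such that $(t_n,x_n+y)$ is a center for large $n$. Hence $x_n/t_n\to c$.
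\end{proof}

\section{Resolution into solitary waves}\label{sec:7}

It remains to identify the profiles and to count them. The first task is handled by the trace formula method for reflectionless operators, cf.~\cite{Craig}.

\begin{theorem}\label{thm:rigid}
Let $X\in\D_E$ be reflectionless. If $X$ has no eigenvalue outside $\Sigma$, then $u=0$ and $\nu=0$. If it has exactly one such eigenvalue $c$, then for some $x_0$
\[
u=U_c(\cdot-x_0),\qquad \dip=\frac{c^2k^2}{(c-u)^2}\,dx,
\]
where the last expression means zero if $k=0$. The square of the eigenfunction is then a multiple of $u$.
\end{theorem}

\begin{proof} We proceed in three steps.

{\bf Step 1. The Green function.} A nonzero Herglotz function is determined, up to a positive factor, by the boundary values of its argument. For $S_x$ these equal $\pi/2$ on $\Sigma$. Outside $\Sigma$, the function $S_x$ is real and increasing, with at most one pole, at $c$. It is positive to the left of the support of $\sigma_x$ and negative to the right of it. Since $S_x\sim-1/\zeta$ at infinity, it follows that
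\[
S_x(\zeta)=-\frac{\zeta-s(x)}{(\zeta-c)\sqrt{\Delta(\zeta)}},
\]
where $\sqrt\Delta\sim\zeta$ at infinity and $s(x)$ lies between $\gamma(c)$ and $c$. If there is no pole, we take $s(x)=c$, with an arbitrary $c\notin\Sigma$ in the case without eigenvalues.

Expanding at infinity shows that the first moment of $\sigma_x$ is $\kappa+c-s(x)$. By the definition of $T$, this moment is also $\frac12\omega(K_x^2)=\kappa+u(x)$. Thus $u=c-s$ lies between $0$ and $c-\gamma(c)$, and
\begin{equation}\label{Gsol}
G:=G_z(x,x)=\frac{\zeta(\zeta-c+u)}{(\zeta-c)\sqrt{\Delta(\zeta)}},\qquad \sigma_x(\{c\})=\frac{u(x)}{\sqrt{\Delta(c)}}.
\end{equation}
This proves the statement about the eigenfunction. It also shows that $u\equiv0$ exactly when there is no eigenvalue.

{\bf Step 2. A polynomial identity.} Normalize $W=1$ and put $\Theta=f_+g_-+g_+f_-$. From \eqref{ode} we get
\[
G'=2zu_xG+\Theta,\qquad \Theta'=2g_+g_-+2\alpha G,\qquad \Theta^2-4Gg_+g_-=1.
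\]
The first equation and \eqref{Gsol} give $\Theta=y/((\zeta-c)\sqrt\Delta)$, where $y=(c-u)u_x$. In particular, $y$ is locally of bounded variation. The other two give $2G\Theta'-\Theta^2+1=4\alpha G^2$, that is,
\begin{equation}\label{poly}
2\zeta(\zeta-c+u)\,y'-y^2+(\zeta-c)^2\Delta(\zeta)=\big(\Delta(\zeta)-2u\zeta-\nu\big)(\zeta-c+u)^2.
\end{equation}
If $u\equiv0$, this says that $\nu=0$.

Both sides of \eqref{poly} are polynomials in $\zeta$ whose coefficients are measures, so we may substitute a continuous function for $\zeta$. Evaluating the identity and its $\zeta$-derivative at $\zeta=c-u$ yields
\begin{equation}\label{yeq}
y^2=u^2\Delta(c-u),\qquad 2(c-u)y'=2u\Delta(c-u)-u^2\Delta'(c-u).
\end{equation}
The coefficients of $\zeta^0$ and $\zeta^2$ yield
\begin{equation}\label{ueq}
(c-u)^2\dip=c^2k^2\,dx,\qquad \nu=-2y'+2cu-3u^2-4\kappa u.
\end{equation}

{\bf Step 3. The shape of $u$.} Suppose that $u\not\equiv0$, and let $O$ be the open set where $u$ lies strictly between $0$ and $c-\gamma(c)$. On $O$ we have $c-u\notin\Sigma$, so $y$ is continuous and nonzero there by \eqref{yeq}. On each component of $O$, the function $u$ is thus a strictly monotone solution of \eqref{soliton}. It cannot reach zero at a finite point, since $|u_x|\le C|u|$ for small $u$.

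Consequently $u$ has no zeros, $O$ consists of two half-lines, and $u=c-\gamma(c)$ on the compact interval between them. If this interval had interior points, the second equation in \eqref{yeq} would give $\Delta'(\gamma(c))=0$. This is false because $\gamma_-\ne\gamma_+$. Hence $u=U_c(\cdot-x_0)$.

The first equation in \eqref{ueq} determines $\dip$, except possibly for an atom at $x_0$. Since $y$ tends to zero at $x_0$, the second equation excludes such an atom.
\end{proof}

Theorems~\ref{thm:refl}, \ref{thm:speed}, and \ref{thm:rigid} show that for every profile $u$ is either zero or a translate of $U_c$ with $c\in\mathcal S$. We can now prove the main result.

\begin{theorem}[Soliton resolution]\label{thm:main}
Let $(\kappa,k)\ne(0,0)$, and let $X(t)$ be an admissible solution of the 2CH system. Let $c_j$ be the limits \eqref{limits}, and put $\mathcal J=\{j\mid c_j\notin\Sigma\}$. There are functions $x_j(t)$, $j\in\mathcal J$, with
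\begin{equation}\label{pos}
\frac{x_j(t)}t\to c_j,\qquad |x_i(t)-x_j(t)|\to\infty\quad(i\ne j)
\end{equation}
as $t\to\infty$, such that for every finite $J\subset\mathcal J$
\begin{equation}\label{res}
\limsup_{t\to\infty}\Big\lVert u(t)-\sum_{j\in J}U_{c_j}(\,\cdot-x_j(t))\Big\rVert_{L^\infty}\le\sup_{j\in\mathcal J\setminus J}\norm{U_{c_j}}_{L^\infty},
\end{equation}
where the supremum of the empty set is zero. In particular, there is $N(t)\to\infty$ such that
\[
\Big\lVert u(t)-\sum_{j\in\mathcal J,\ |j|\le N(t)}U_{c_j}(\,\cdot-x_j(t))\Big\rVert_{L^\infty}\to0.
\]
If $k=0$, both statements also hold in the norm $\sup_y\norm{\cdot}_{H^1(y,y+1)}$, and moreover $\sup_y\dip(t,[y,y+1])\to0$.
\end{theorem}

\begin{proof} The proof has three steps.

{\bf Step 1. Choice of the positions.} Fix $c\in\mathcal S$, write $J_c=\{j_1,\dots,j_d\}$, and put $z=1/(2c)$. We define $x_{j_l}(t)$ by induction on $l$. The corresponding eigenvectors of $X(t)$ span a space of dimension $d$. It therefore contains a unit vector $(f,w)$ with $f(x_{j_i}(t))=0$ for all $i<l$. Let $x_{j_l}(t)$ be a point where $|f|$ is maximal.

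As $t\to\infty$, the $d$ eigenvalues tend to $c$. Hence $w-zf\to0$ in $L^2(\dip)$ and $Q_z(f,f)\to0$. The first fact gives $\norm f_H\ge a$, and then \eqref{coer} gives $\max|f|\ge a$ for large $t$.

Let $t_n\to\infty$, and pass to a subsequence such that a profile exists along $(t_n,x_{j_l}(t_n))$. By Lemma~\ref{lem:ode}, we may assume that the translates of the $d$ eigenfunctions, and hence those of $f$, converge locally uniformly to solutions for the profile at the parameter $z$. The limit $f^*$ of $f$ belongs to $H$, is nonzero, and has maximal modulus at the origin. So $c$ is an eigenvalue of the profile.

By Theorem~\ref{thm:speed}, $x_{j_l}(t_n)/t_n\to c$. By Theorem~\ref{thm:rigid}, the profile has $u=U_c(\cdot-x_0)$, and $(f^*)^2$ is a multiple of this function. It follows that $x_0=0$ and that $f^*$ has no zeros. The latter forces $|x_{j_l}(t_n)-x_{j_i}(t_n)|\to\infty$ for $i<l$.

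Since the sequence $t_n$ was arbitrary, \eqref{pos} holds for indices in the same set $J_c$. For indices with different speeds, the separation follows from $x_j(t)/t\to c_j$. We have also shown that every profile along $(t_n,x_j(t_n))$ has $u=U_{c_j}$.

{\bf Step 2. There are no other solitary waves.} Suppose that a profile along $(t_n,y_n)$ is a translate of $U_c$, and that $|y_n-x_j(t_n)|\to\infty$ for all $j\in J_c$. Evaluate the kernel $\Pi_{t_n}$ at the $d+1$ points $y_n$ and $x_j(t_n)$, $j\in J_c$. By \eqref{Pi}, \eqref{Piconv}, and Theorem~\ref{thm:rigid}, the resulting matrix converges to a diagonal matrix with positive diagonal entries. But its rank is at most $d$, which is a contradiction. Thus $y_n-x_j(t_n)$ is bounded along a subsequence for some $j\in J_c$.

{\bf Step 3. Uniform convergence.} Let $t_n\to\infty$ and $y_n\in\R$ be arbitrary. Pass to a subsequence such that a profile exists along $(t_n,y_n)$, and such that $y_n-x_j(t_n)$ converges in $[-\infty,\infty]$ for each $j\in\mathcal J$. By \eqref{pos}, at most one of these limits is finite.

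Suppose first that the limit is finite for some $j\in J$. By Step 1, the translates of $u(t_n)$ and of the sum in \eqref{res} then converge locally uniformly to the same function. Otherwise, the translates of the sum tend to zero. By Steps 1 and 2, those of $u(t_n)$ tend either to zero or to a translate of $U_{c_j}$ with $j\notin J$. This proves \eqref{res}. The right-hand side of \eqref{res} tends to zero as $J$ exhausts $\mathcal J$, and a diagonal argument yields $N(t)$.

If $k=0$, every profile has $\mu=u_x^2\,dx$ by Theorem~\ref{thm:rigid}. The translates of $\mu(t_n)\ge u_x^2(t_n)\,dx$ converge vaguely to this measure, while those of $u_x(t_n)$ converge weakly in $L^2$. Hence the translates of $u(t_n)$ converge strongly in $H^1_{\rm loc}$, and those of $\dip(t_n)$ tend vaguely to zero. The preceding argument then applies in the stronger norm.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:mono}, a conservative solution produces exactly one solitary wave for each eigenvalue of its initial data outside $\Sigma$, and that eigenvalue is its speed. Any other admissible continuation of the same data produces at most as many, and its $j$th wave is at most as high as the $j$th wave of the conservative solution. If the data have no eigenvalue outside $\Sigma$, then $\norm{u(t)}_{L^\infty}\to0$ for every admissible continuation.
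\end{remark}

\begin{thebibliography}{99}

\bibitem{BKST} A. Boutet de Monvel, A. Kostenko, D. Shepelsky, and G. Teschl. Long-time asymptotics for the Camassa--Holm equation. {\em SIAM J. Math. Anal.} 41:1559--1588, 2009.

\bibitem{BP} S. V. Breimesser and D. B. Pearson. Asymptotic value distribution for solutions of the Schr\"odinger equation. {\em Math. Phys. Anal. Geom.} 3:385--403, 2000.

\bibitem{BC} A. Bressan and A. Constantin. Global conservative solutions of the Camassa--Holm equation. {\em Arch. Ration. Mech. Anal.} 183:215--239, 2007.

\bibitem{BC2} A. Bressan and A. Constantin. Global dissipative solutions of the Camassa--Holm equation. {\em Anal. Appl.} 5:1--27, 2007.

\bibitem{CH} R. Camassa and D. D. Holm. An integrable shallow water equation with peaked solitons. {\em Phys. Rev. Lett.} 71:1661--1664, 1993.

\bibitem{CEK} X.-K. Chang, J. Eckhardt, and A. Kostenko. Infinite-peakon solutions of the Camassa--Holm equation. arXiv:2509.23826, 2025.

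\bibitem{CLLW} R. M. Chen, Y. Lan, Y. Liu, and Z. Wang. Asymptotic stability of smooth solitons and multi-solitons for the Camassa--Holm equation. arXiv:2601.17793, 2026.

\bibitem{CT} J. M. Combes and L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. {\em Comm. Math. Phys.} 34:251--270, 1973.

\bibitem{CI} A. Constantin and R. I. Ivanov. On an integrable two-component Camassa--Holm shallow water system. {\em Phys. Lett. A} 372:7129--7132, 2008.

\bibitem{Craig} W. Craig. The trace formula for Schr\"odinger operators on the line. {\em Comm. Math. Phys.} 126:379--407, 1989.

\bibitem{DL} R. J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. {\em Invent. Math.} 98:511--547, 1989.

\bibitem{Eck} J. Eckhardt. The inverse spectral transform for the conservative Camassa--Holm flow with decaying initial data. {\em Arch. Ration. Mech. Anal.} 224:21--52, 2017.

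\bibitem{EK} J. Eckhardt and A. Kostenko. An isospectral problem for global conservative multi-peakon solutions of the Camassa--Holm equation. {\em Comm. Math. Phys.} 329:893--918, 2014.

\bibitem{EK2} J. Eckhardt and A. Kostenko. The conservative Camassa--Holm flow with step-like irregular initial data. {\em Proc. Lond. Math. Soc.} 130:e70050, 2025.

\bibitem{ET} J. Eckhardt and G. Teschl. On the isospectral problem of the dispersionless Camassa--Holm equation. {\em Adv. Math.} 235:469--495, 2013.

\bibitem{GGH} M. Grasmair, K. Grunert, and H. Holden. On the equivalence of Eulerian and Lagrangian variables for the two-component Camassa--Holm system. arXiv preprint, 2017.

\bibitem{GHR4} K. Grunert, H. Holden, and X. Raynaud. Global solutions for the two-component Camassa--Holm system. {\em Comm. Partial Differential Equations} 37:2245--2271, 2012.

\bibitem{GHR5} K. Grunert, H. Holden, and X. Raynaud. Global dissipative solutions of the two-component Camassa--Holm system for initial data with nonvanishing asymptotics. {\em Nonlinear Anal. Real World Appl.} 17:203--244, 2014.

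\bibitem{GHR} K. Grunert, H. Holden, and X. Raynaud. A continuous interpolation between conservative and dissipative solutions for the two-component Camassa--Holm system. {\em Forum Math. Sigma} 3:e1, 2015.

\bibitem{HR} H. Holden and X. Raynaud. Global conservative solutions of the Camassa--Holm equation --- a Lagrangian point of view. {\em Comm. Partial Differential Equations} 32:1511--1549, 2007.

\bibitem{HI} D. D. Holm and R. I. Ivanov. Two-component CH system: inverse scattering, peakons and geometry. {\em Inverse Problems} 27:045013, 2011.

\bibitem{IT} M. Ifrim and D. Tataru. Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension. {\em Nonlinearity} 28:2661--2675, 2015.

\bibitem{Len} J. Lenells. Traveling wave solutions of the Camassa--Holm equation. {\em J. Differential Equations} 217:393--430, 2005.

\bibitem{MM} Y. Martel and F. Merle. Asymptotic stability of solitons for subcritical generalized KdV equations. {\em Arch. Ration. Mech. Anal.} 157:219--254, 2001.

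\bibitem{Mol} L. Molinet. A Liouville property with application to asymptotic stability for the Camassa--Holm equation. {\em Arch. Ration. Mech. Anal.} 230:185--230, 2018.

\bibitem{OR} P. J. Olver and P. Rosenau. Tri-Hamiltonian duality between solitons and solitary-wave solutions having compact support. {\em Phys. Rev. E} 53:1900--1906, 1996.

\bibitem{Rem} C. Remling. The absolutely continuous spectrum of Jacobi matrices. {\em Ann. of Math.} 174:125--171, 2011.

\bibitem{XZ} Z. Xin and P. Zhang. On the weak solutions to a shallow water equation. {\em Comm. Pure Appl. Math.} 53:1411--1433, 2000.

\end{thebibliography}
\end{document}
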